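\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{\bf\Large Flows with prescribed $A_\infty(\R^n)$ density and the quasiconformal Jacobian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{11.5cm}\small
\noindent{\bf Abstract}. We prove that $e^{nu}$ is comparable to the density of a quasiconformal flow on $\R^n$ whenever $u$ has small mean oscillation along curves. Among conditions that are stable under truncation, this one is also necessary, and there the strong $A_\infty$ condition of David and Semmes does characterize quasiconformal Jacobians up to a small power. We also prove that a metric space is bi-Lipschitz equivalent to $\R^n$ if and only if it has a quasisymmetric parametrization satisfying the $A_\infty$ condition, in both directions, for one-dimensional Hausdorff content.
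\end{minipage}
\end{center}

\section{\large Statement of main results}

Fix $n\ge2$ and let $\phi$ be a flow of a vector field $b$ on $[0,1]\times\R^n$:
$$
\phi(t,x)=x+\int_0^t b(s,\phi(s,x))\,ds .
$$
Reimann \cite{R} proved that, under a growth condition, $\phi(t,\cdot)$ is quasiconformal when
$$
S_Ab=\tfrac12(Db+Db^T)-\tfrac1n(\operatorname{div}b)\,I
$$
is bounded. The density $J_\phi=\det D\phi$ is then an $A_\infty$ weight \cite{G}. Jiang, Li and Xiao \cite{JLX} obtained $A_\infty$ densities on the line from the hypothesis $\partial_xb\in L^1(0,1;\BMO(\R))$. On the line the densities are fully understood: $e^u$ is an $A_\infty$ weight if $u$ is small in $\BMO$, and every such weight is the derivative of a quasisymmetric map. In higher dimensions one faces the following question.
$$
\boxed{\text{Which weights are comparable to densities of quasiconformal flows and maps?}}
$$

For maps this is the quasiconformal Jacobian problem of David and Semmes \cite{DS}; see the survey \cite{BHS1}. Call $w$ a \emph{quasiconformal Jacobian} if $C^{-1}w\le J_f\le Cw$ a.e.\ for some quasiconformal $f:\R^n\to\R^n$. Put
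$$
\delta_w(x,y)=\Big(\int_{B_{xy}}w\Big)^{1/n},
$$
where $B_{xy}$ is the ball with diameter $[x,y]$. The weight is \emph{strong $A_\infty$} with constant $A$ if $[w]_{A_\infty}\le A$ and
\begin{equation}\label{strong}
\delta_w(x_0,x_m)\le A\sum_{k=1}^m\delta_w(x_{k-1},x_k)\qquad\forall\ x_0,\dots,x_m\in\R^n.
\end{equation}
Then $\delta_w$ is comparable to a metric $d_w$. Quasiconformal Jacobians are strong $A_\infty$, quantitatively. A strong $A_\infty$ weight is a quasiconformal Jacobian exactly when $(\R^n,d_w)$ is bi-Lipschitz equivalent to $\R^n$ \cite{DS,BHS1}.

David and Semmes asked whether every strong $A_\infty$ weight is a quasiconformal Jacobian. Semmes \cite{S} gave a counterexample in $\R^3$, Laakso \cite{L} gave one in the plane, and Bishop \cite{B} gave one that is an $A_1$ weight. The positive results concern weights given by potentials. Bonk and Lang \cite{BL} treated logarithmic potentials in the plane. Kovalev, Maldonado and Wu \cite{KM,KMW} constructed monotone maps from integral kernels. Bonk, Heinonen and Saksman \cite{BHS2} used Reimann's flows to treat logarithmic potentials of small measures in all dimensions.

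Our first result identifies the space that takes over the role of $\BMO(\R)$. A polygonal curve $\gamma$, parametrized by arc length, is called \emph{regular} if every subcurve $\sigma$ satisfies $\ell(\sigma)\le10\diam\sigma$. Let $B_\gamma$ be the ball of radius $\ell(\gamma)$ centred at the initial point of $\gamma$. A property holds for \emph{almost every} regular $\gamma$ if it holds for almost every translate of each regular curve. For $u\in L^1_\loc(\R^n)$, let $\|u\|_\Gamma$ be the least $M\in[0,\infty]$ such that
$$
\frac1{\ell(\gamma)}\int_\gamma|u-u_{B_\gamma}|\,ds\le M\qquad\text{for almost every regular }\gamma,
$$
where $u_B$ is the mean of $u$ over $B$. We write $u\in\BMO_\Gamma$ if $\|u\|_\Gamma<\infty$.

\begin{thm}\label{main}
There are $\eps_n>0$ and $C_n$ with the following property. If $\|u\|_\Gamma\le\eps_n$, then some vector field $b$ with $\|S_Ab\|_\infty\le C_n\|u\|_\Gamma$ has a flow of quasiconformal homeomorphisms $\phi(t,\cdot)$ of $\R^n$ satisfying
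\begin{equation}\label{flow}
\big|e^{-tu(x)}D\phi(t,x)-I\big|\le C_n\,t\,\|u\|_\Gamma\le\tfrac12\qquad\text{for all }t\in[0,1]\text{ and a.e. }x .
\end{equation}
In particular $J_{\phi(t,\cdot)}\approx e^{ntu}$. Moreover, the following are equivalent for $u\in L^1_\loc(\R^n)$.
\begin{itemize}
\item[\rm(a)] $u\in\BMO_\Gamma$.
\item[\rm(b)] For some $\tau>0$, the weights $e^{n\eta(u)}$, with $\eta:\R\to\R$ any $\tau$-Lipschitz function, are quasiconformal Jacobians with uniform constants.
\item[\rm(c)] For some $\tau>0$, the weights $e^{-n\tau|u-\lambda|}$, $\lambda\in\R$, are strong $A_\infty$ with a uniform constant $A$.
\end{itemize}
Under {\rm(c)} one has $\|u\|_\Gamma\le C(n,A)/\tau$.
\end{thm}

The implication from (c) to (b) upgrades theorems on strong $A_\infty$ weights automatically. Suppose that a seminorm satisfies $\|\,|u-\lambda|\,\|\le C\|u\|$, and that $e^{nu}$ is strong $A_\infty$ with a uniform constant whenever $\|u\|$ is small. Then $\|u\|_\Gamma\le C\|u\|$, so $e^{nu}$ is a quasiconformal Jacobian whenever $\|u\|$ is small. Thus $\BMO_\Gamma$ is the largest space of this kind for either problem. For example, Costea \cite{C} proved the hypothesis for the Morrey seminorm
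$$
\sup_{x,r}\Big(r^{p-n}\int_{B(x,r)}|\nabla u|^p\Big)^{1/p},\qquad n-1<p\le n .
$$

The space $\BMO_\Gamma$ also allows singularities on fractal sets. Recall that $w\in RH_\infty$ means $w\le Cw_B$ a.e.\ on every ball $B$. A set $E$ is \emph{porous} if, for some $\kappa>0$, every ball of radius $r$ contains a point at distance at least $\kappa r$ from $E$. It is \emph{porous on lines} if the same holds for every segment of length $r$.

\begin{cor}\label{cor1}
{\rm(i)} If $w\in RH_\infty$ is strong $A_\infty$, then $w^t$ is a quasiconformal Jacobian for all sufficiently small $|t|$.

{\rm(ii)} Let $E\ne\emptyset$ be closed and porous. Then $\dist(\cdot,E)^\alpha$ is a quasiconformal Jacobian for some $\alpha>0$ if and only if $E$ is porous on lines. In that case $\log\dist(\cdot,E)\in\BMO_\Gamma$, and every sufficiently small $|\alpha|$ works.
\end{cor}

So for $RH_\infty$ weights the question of David and Semmes has a positive answer after passing to a small power. This passage is needed, since the counterexamples in \cite{S,L} are built from positive powers of distance functions. Taking $E$ to be a point and integrating, we see that the logarithmic potential of a measure $\mu$ has $\|u\|_\Gamma\le C\|\mu\|$. This recovers the Jacobian theorem of \cite{BHS2}. The closest precursor of (ii) is \cite{KMW}, where distance weights are shown to satisfy a doubling condition on thin boxes.

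Our second result needs no smallness. Let $\mathcal H^1_\infty$ denote one-dimensional Hausdorff content. We call a quasisymmetric homeomorphism $h$ from $\R^n$ onto a metric space \emph{strongly quasisymmetric} if for every $\eps>0$ there is $\eta>0$ such that, for all balls $B$ and all $E\subset B$, each of the numbers
\begin{equation}\label{sqs}
\frac{\mathcal H^1_\infty(E)}{\diam B},\qquad\frac{\mathcal H^1_\infty(hE)}{\diam hB}
\end{equation}
is at most $\eps$ whenever the other is at most $\eta$. For an increasing map $h:\R\to\R$ this says that $h$ has an $A_\infty$ density, as in \cite{JLX}.

\begin{thm}\label{param}
A metric space $X$ is bi-Lipschitz equivalent to $\R^n$ if and only if there is a strongly quasisymmetric homeomorphism $h:\R^n\to X$. In particular, a weight $w$ is a quasiconformal Jacobian if and only if it is strong $A_\infty$ and some quasiconformal self-map of $\R^n$ is strongly quasisymmetric as a map onto $(\R^n,d_w)$.
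\end{thm}

\begin{cor}\label{cor2}
Let $h:\R^n\to X$ be a quasisymmetric homeomorphism and let $E\neq\emptyset$ be closed. Suppose that on each ball $B(x,\frac12\dist(x,E))$ the map $h$ is bi-Lipschitz up to a scale factor, with a uniform constant. If $E$ and $hE$ both have Assouad dimension less than one, then $X$ is bi-Lipschitz equivalent to $\R^n$.
\end{cor}

The hypothesis on $hE$ alone is not enough, as the Antoine necklace example of \cite{S} shows. We also stress what is not proved here. Theorem \ref{main} concerns small powers, and the criterion in Theorem \ref{param} allows a change of variables. An intrinsic description of all quasiconformal Jacobians remains open.

Both proofs reduce the construction of a map to an inequality for closed polygons, and prove that inequality by cutting off loops one at a time. Passing from such an inequality to a potential is a classical duality \cite{Ro,Su}. Circulation estimates for critical Sobolev functions are due to Bourgain, Brezis and Mironescu \cite{BBM}; see also \cite{VS}. Hernandez and Spector \cite{HS} used loop cutting for such estimates, and the idea of prescribing a Jacobian along a flow comes from \cite{BHS2}. The new point in Theorem \ref{main} is that the loops are cut according to weighted length, and a bootstrap shows that they are regular for Euclidean length as well. The new point in Theorem \ref{param} is that forward motion in a cone is paid for by backward motion at all scales at once.

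Section \ref{s2} treats oscillation on curves and Hausdorff content. Section \ref{s3} contains the two inequalities for closed polygons, and Section \ref{s4} derives the theorems from them.

\medskip
\noindent{\bf Notation}. {\it The letters $C,c$ denote positive constants that may change from line to line. Matrices carry the operator norm. For the basic theory of quasisymmetric maps see \cite{H}.}

\section{\large Weights, oscillation on curves and content}\label{s2}

\begin{lem}\label{basic}
If $\eta$ is $\tau$-Lipschitz and $\psi\ge0$ is a mollifier, then
$$
\|u\|_{\BMO}\le C\|u\|_\Gamma,\qquad\|\eta(u)\|_\Gamma\le C\tau\|u\|_\Gamma,\qquad\|u*\psi\|_\Gamma\le\|u\|_\Gamma .
$$
\end{lem}
\begin{proof}
Let $M=\|u\|_\Gamma$, fix $r>0$, and put $m(x)=u_{B(x,r)}$. Testing on a segment of length $r$ with both orientations gives $|m(x)-m(y)|\le2M$ whenever $|x-y|=r$. Two such steps join any two points at distance at most $2r$. Hence
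$$
\int_{B(x,r)}|u-m(x)|\le\int_{B(x,2r)}\frac1r\int_0^r|u(z+se_1)-m(x)|\,ds\,dz\le5M|B(x,2r)|.
$$
The second estimate follows from the first and from
$|\eta(u)-\eta(u)_B|\le\tau|u-u_B|+\tau|u-u_B|_B$. The third follows from Fubini's theorem.
\end{proof}

\begin{lem}\label{JN}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $u$ be continuous with $\|u\|_\Gamma\le\eps\le\eps_0$. Let $\gamma$ be a regular curve of length $\ell$ in a closed ball $B$ of radius $r\ge\ell$, and put $\lambda=1+\log(r/\ell)$. Then for $t\in[0,1]$,
\begin{equation}\label{jn1}
e^{-C\eps\lambda}\le\frac1\ell\int_\gamma e^{t(u-u_B)}\,ds\le e^{C\eps\lambda},\qquad
\int_\gamma|u-u_B|\,e^{|u-u_B|}\,ds\le C\eps r .
\end{equation}
\end{lem}
\begin{proof}
Subcurves of $\gamma$ are regular, so $u\circ\gamma$ has norm at most $2\eps$ in $\BMO([0,\ell])$. By Lemma \ref{basic}, its mean differs from $u_B$ by at most $C\eps\lambda$. The John--Nirenberg inequality gives
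$$
\frac1\ell\int_\gamma\exp\big(c|u-u_B|/\eps\big)\,ds\le e^{C\lambda}.
$$
By Jensen's inequality, the mean of $e^{2|u-u_B|}$ on $\gamma$ is at most $e^{C\eps\lambda}$, and the mean of $|u-u_B|^2$ is at most $C\eps^2\lambda^2$. Both claims now follow from the Cauchy--Schwarz inequality, since $\ell\lambda e^{C\eps\lambda}\le Cr$ for small $\eps$.
\end{proof}

The next lemma is a variant of the John--Str\"omberg lemma \cite{St} in which the good proportion may be small.

\begin{lem}\label{JS}
Let $g:I_0\to[-\infty,\infty]$ be measurable on an interval $I_0$, and assign a real number $a_I$ to each dyadic subinterval $I$. Suppose that $|a_I-a_{I'}|\le M$ whenever $I'$ is a half of $I$, and that $|g-a_I|\le M$ on a subset of $I$ of measure at least $\kappa|I|$. Then
$$
\int_{I_0}|g-a_{I_0}|\le9M\kappa^{-1}|I_0| .
$$
\end{lem}
\begin{proof}
Put $m(s)=\sup_{I\ni s}|a_I-a_{I_0}|$. By the density theorem, $g$ is finite a.e.\ and $|g-a_{I_0}|\le M+m$ a.e. For $j\ge1$, the set $U_j=\{m>4Mj\}$ is the union of the maximal $I$ with $|a_I-a_{I_0}|>4Mj$. On a proportion $\kappa$ of each such $I$ we have
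$$
4Mj-M<|g-a_{I_0}|\le4Mj+2M.
$$
These ranges are disjoint, so $\kappa\sum_j|U_j|\le|I_0|$. Finally, $\int m\le4M(|I_0|+\sum_j|U_j|)$.
\end{proof}

\begin{lem}\label{lower}
If $w=e^{nu}$ is strong $A_\infty$ with constant $A$, then $\|u\|_{\BMO}\le C(n,A)$ and
$$
\int_\gamma e^{u-u_{B_\gamma}}\,ds\ge c(n,A)\,\ell(\gamma)\qquad\text{for almost every regular }\gamma .
$$
\end{lem}
\begin{proof}
The $\BMO$ bound is classical. Choose $x,y\in\gamma$ with $|x-y|\ge\ell(\gamma)/10$, and apply \eqref{strong} to a fine subdivision of the part of $\gamma+z$ between $x+z$ and $y+z$. As the mesh tends to zero, the sum converges in $L^1_\loc(dz)$ to a dimensional multiple of the integral of $w^{1/n}$ over that part. This follows from continuity of translation in $L^1$. Hence, for a.e.\ $z$,
$$
\delta_w(x+z,y+z)\le CA\int_{\gamma+z}e^u\,ds .
$$
By Jensen's inequality and the $\BMO$ bound, the left side is at least $c\,\ell(\gamma)\exp(u_{B_\gamma+z})$.
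\end{proof}

For the rest of this section let $h:\R^n\to X$ be strongly quasisymmetric. We identify $X$ with $\R^n$, write $d(x,y)$ for its metric, and write $e(A)$ and $d(A)$ for the Euclidean diameter and the $d$-diameter of $A$. Constants may depend on $n$ and on the data of $h$. Quasisymmetry gives
\begin{equation}\label{qs}
A\cap A'\ne\emptyset,\quad e(A)\le\lambda e(A')\quad\Longrightarrow\quad d(A)\le\omega(\lambda)\,d(A'),
\end{equation}
where $\omega(\lambda)\to0$ as $\lambda\to0$.

A family $\mathcal G$ of dyadic cubes \emph{dominates} a family $\mathcal F$ if each cube of $\mathcal F$ lies in a cube of $\mathcal G$. For $g\in\{e,d\}$ and finite $\mathcal F$, let $H_g(\mathcal F)$ be the least value of $\sum_{R\in\mathcal G}g(R)$ over all dominating families $\mathcal G$.

This number is comparable to the content of $\bigcup\mathcal F$ in the corresponding metric. Indeed, by \eqref{qs} any cover can be replaced by a cover by dyadic cubes, at the cost of a constant factor. If a maximal cube $Q\in\mathcal F$ lies in no cube of that cover, then the covering cubes inside $Q$ have total size at least $g(Q)$, because $Q$ is connected. They can therefore be replaced by $Q$. Thus \eqref{sqs} applies to the ratios $H_g(\mathcal F)/g(Q_0)$ for families of subcubes of a dyadic cube $Q_0$.

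\begin{lem}\label{sparse}
For each $\eps>0$ there is $M$ with the following property. Let $\{g,g'\}=\{e,d\}$, and let $\mathcal F$ be a finite family of dyadic subcubes of $Q_0$ such that
$$
\frac{g'(Q)}{g'(Q_0)}\le\frac1M\,\frac{g(Q)}{g(Q_0)}\qquad\forall\ Q\in\mathcal F .
$$
Then $H_g(\mathcal F)\le\eps g(Q_0)$.
\end{lem}
\begin{proof}
We use Melnikov's selection argument; see \cite{OV}. Normalize $g(Q_0)=g'(Q_0)=1$. Let $\mathcal S\subset\mathcal F$ be maximal subject to
$$
\sum_{Q\in\mathcal S,\ Q\subset R}g(Q)\le2g(R)\qquad\text{for all dyadic }R\subset Q_0 .
$$
Then $\sum_{\mathcal S}g'(Q)\le2/M$. For large $M$, \eqref{sqs} gives $H_g(\mathcal S)\le\eps/4$, and the constraint gives $\sum_{\mathcal S}g(Q)\le\eps/2$. Each cube of $\mathcal F\setminus\mathcal S$ lies in some $R$ for which the displayed sum exceeds $g(R)$. The maximal such cubes $R$ are disjoint, so their total size is at most $\eps/2$. Together with $\mathcal S$ they dominate $\mathcal F$.
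\end{proof}

\begin{lem}\label{pack}
Suppose that a finite list of dyadic cubes, with repetitions allowed, satisfies $\sum_{Q\subset R}e(Q)\le\Lambda e(R)$ for all dyadic $R$. Then $\sum_{Q\subset R}d(Q)\le C\Lambda d(R)$ for all dyadic $R$.
\end{lem}
\begin{proof}
Let $A<\infty$ be the best constant in the conclusion for this list, and take $M$ from Lemma \ref{sparse} with $\eps=1/2$. Fix $R$. The cubes with $d(Q)/d(R)<Me(Q)/e(R)$ contribute at most $M\Lambda d(R)$. The others are dominated by a family of total $d$-size at most $d(R)/2$, so they contribute at most $Ad(R)/2$. Hence $A\le M\Lambda+A/2$.
\end{proof}

\section{\large Key a priori estimates for closed polygons}\label{s3}

A \emph{chain} is a finite sequence $x_0,\dots,x_m$ in $\R^n$ whose consecutive points are distinct. It is \emph{closed} if $x_m=x_0$.

\begin{lem}\label{pot}
Let $c:\R^n\times\R^n\to\R$ vanish on the diagonal, and suppose that $\sum_kc(x_{k-1},x_k)\ge0$ for every closed chain. Then there is $v:\R^n\to\R$ with $v(0)=0$ and $v(y)-v(x)\le c(x,y)$ for all $x,y$.
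\end{lem}
\begin{proof}
Let $v(y)$ be the infimum of the sums over chains from $0$ to $y$. It is finite, since $v(y)\ge-c(y,0)$. Appending one step to a chain gives the inequality.
\end{proof}

\begin{prop}\label{circ}
There is $\eps_1=\eps_1(n)>0$ with the following property. Let $u$ be bounded and continuous with $\|u\|_\Gamma\le\eps\le\eps_1$. Let $t\in[0,1]$, and let $g$ be Lipschitz with $|\nabla g|\le2e^{tu}$ a.e. Then there is a Lipschitz function $v$ with $v(0)=0$ and
$$
|\nabla v-u\nabla g|\le C\eps\,e^{tu}\quad\text{a.e.},
$$
where $C$ depends only on $n$.
\end{prop}
\begin{proof}
Put $L(\gamma)=\int_\gamma e^{tu}\,ds$. Since $u$ is continuous, $|dg|\le2e^{tu}ds$ on every segment.

\medskip
\noindent{\bf Step 1 - from weighted to Euclidean regularity}. We claim that a polygonal curve $\sigma$ is regular if each of its subcurves $\sigma'$ contains points $x,y$ with
\begin{equation}\label{wreg}
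L(\sigma')\le4L([x,y]).
\end{equation}
Subcurves of $\sigma$ of sufficiently small length have at most two edges, so they are regular. Suppose that all subcurves of length at most $s$ are regular, and let $\sigma'$ have length $\ell\le2s$. Apply \eqref{jn1}, with $B$ the closure of $B_{\sigma'}$, to the two halves of $\sigma'$ and to the segment $[x,y]$. Then \eqref{wreg} gives
$$
e^{-C\eps}\ell\le4e^{C\eps}|x-y|\big(\ell/|x-y|\big)^{C\eps}.
$$
For small $\eps_1$ this forces $\ell\le10|x-y|$. So all subcurves of length at most $2s$ are regular, and the claim follows by iteration.

\medskip
\noindent{\bf Step 2 - cutting off loops}. We show that every closed polygon $\gamma$ satisfies
\begin{equation}\label{loop}
\Big|\int_\gamma u\,dg\Big|\le C_1\eps L(\gamma),
\end{equation}
by induction on the number of edges. Let $x_0,\dots,x_m=x_0$ be the vertices, and let $\gamma_{ij}$ be the part of $\gamma$ from $x_i$ to $x_j$. Choose $i<j$, with $j-i$ minimal, such that
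$$
L(\gamma_{ij})\ge2L([x_i,x_j]).
$$
The pair $(0,m)$ qualifies, and necessarily $j-i\ge2$.

A subcurve of $\gamma_{i,j-1}$ consists of at most two partial edges and one piece $\gamma_{ab}$ with $b-a<j-i$. By minimality it satisfies \eqref{wreg}. So $\gamma_{i,j-1}$ is regular by Step 1.

The loop $\beta=\gamma_{ij}\cup[x_j,x_i]$ is therefore made of at most three regular curves: $\gamma_{i,j-1}$ and two segments. Let $r$ be the largest of their lengths. Then $\beta$ lies in $B=\overline B(x_i,r)$. Since $\int_\beta dg=0$, the estimates \eqref{jn1} give
$$
\Big|\int_\beta u\,dg\Big|=\Big|\int_\beta(u-u_B)\,dg\Big|\le C\eps\,e^{tu_B}r\le C\eps L(\beta)\le C_0\eps L(\gamma_{ij}).
$$
Replace $\gamma_{ij}$ by $[x_i,x_j]$ in $\gamma$, or delete it if $x_i=x_j$. The new closed polygon $\gamma'$ has fewer edges, and
$$
L(\gamma')\le L(\gamma)-\tfrac12L(\gamma_{ij}),\qquad\int_\gamma u\,dg=\int_{\gamma'}u\,dg+\int_\beta u\,dg .
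$$
The induction closes with $C_1=2C_0$.

\medskip
\noindent{\bf Step 3 - the potential}. By \eqref{loop}, Lemma \ref{pot} applies to
$$
c(x,y)=\int_{[x,y]}u\,dg+C_1\eps L([x,y]).
$$
Using its conclusion for both $(x,y)$ and $(y,x)$, we obtain
$$
\Big|v(y)-v(x)-\int_{[x,y]}u\,dg\Big|\le C_1\eps L([x,y]).
$$
Thus $v$ is Lipschitz, and the stated bound holds wherever $v$ and $g$ are both differentiable.
\end{proof}

We turn to the estimate behind Theorem \ref{param}. Let $h$, $e$ and $d$ be as in Section \ref{s2}, and fix $i\in\{1,\dots,n\}$. A step from $x$ to $y$ is \emph{forward} if
$$
y_i-x_i=\max_k|y_k-x_k| .
$$
For a chain $\gamma$, let $F(\gamma)$ be the sum of $d(x,y)$ over its forward steps, and let $N(\gamma)$ be the sum over its other steps. Diameters of chains refer to their vertex sets. A subchain consists of consecutive steps.

\begin{prop}\label{cone}
There is $K\ge1$ such that $F(\gamma)\le KN(\gamma)$ for every closed chain $\gamma$.
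\end{prop}
\begin{proof}
{\bf Step 1 - the cost of returning}. We first show that every closed chain satisfies
\begin{equation}\label{return}
N(\gamma)\ge c_0\,d(\gamma).
\end{equation}
The linear forms $x_i$ and $x_i+x_k$, $k\ne i$, form a basis of the dual space, and none of them decreases along a forward step. One of them has oscillation at least $c\,e(\gamma)$ on the vertices. As $\gamma$ is closed, each intermediate level of this form is crossed downwards, necessarily by a step that is not forward.

Let $E$ be the union of the segments of all steps that are not forward. We have shown that $\mathcal H^1_\infty(E)\ge c\,e(\gamma)$. Apply \eqref{sqs} in a ball of radius $2e(\gamma)$ centred at a vertex. This gives $\mathcal H^1_\infty(hE)\ge c\,d(\gamma)$. By \eqref{qs}, $\mathcal H^1_\infty(hE)\le CN(\gamma)$, and \eqref{return} follows.

\medskip
\noindent{\bf Step 2 - chains of bounded turning}. Suppose that $e(\sigma)\le T|p-q|$ for every subchain $\sigma$ of $\gamma$, where $p,q$ are the ends of $\sigma$. We claim that
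\begin{equation}\label{turning}
F(\gamma)\le K_T\big(N(\gamma)+d(\gamma)\big).
\end{equation}

Let $\Lambda\ge2\sqrt n$ be a constant to be chosen. We partition $\gamma$ into consecutive subchains called \emph{blocks}, which initially are the single steps. Suppose that some run of consecutive blocks, with union $P$, satisfies
$$
\sum e(Q)\ge\Lambda e(P).
$$
Choose such a run with the fewest blocks, and merge it into a new block $P$. The merged blocks are the \emph{children} of $P$. Repeat as long as possible. The blocks that remain at the end are the children of a formal root, whose underlying chain is $\gamma$. Let $\mathcal P$ be the set of all blocks created by merging. By minimality, any run of children of one parent, with union $U$, satisfies
\begin{equation}\label{run}
\sum e(Q)\le(\Lambda+1)\,e(U).
\end{equation}

To each block $Q$ attach the dyadic cube $Q^*$ that contains its initial vertex and satisfies $e(Q)/2<e(Q^*)\le e(Q)$. By \eqref{qs}, $d(Q^*)\approx d(Q)$. Fix a parent $P$ and a dyadic cube $R$, and consider the children $Q$ of $P$ with $Q^*\subset R$. By bounded turning, the run from the first of them to the last has diameter at most $(T+2)e(R)$. So \eqref{run} gives
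\begin{equation}\label{packing}
\sum_{Q\text{ child of }P,\ Q^*\subset R}e(Q)\le C_T\Lambda\,e(R).
\end{equation}
All the cubes $Q^*$ belonging to children of $P$ lie in boundedly many dyadic cubes $Q_0$ that meet $P$ and have $e(Q_0)\approx e(P)$. These satisfy $d(Q_0)\approx d(P)$. Lemma \ref{pack} therefore yields
\begin{equation}\label{upper}
\sum_{Q\text{ child of }P}d(Q)\le C_T\Lambda\,d(P).
\end{equation}

Now let $P\in\mathcal P$. Call a child \emph{active} unless it is a single forward step. A forward step $Q$ increases $x_i$ by at least $e(Q)/\sqrt n$. An active child decreases $x_i$ by at most $e(Q)$, and the net increase along $P$ is at most $e(P)$. Hence
$$
\Lambda e(P)\le\sum_{\text{children}}e(Q)\le\sqrt n\,e(P)+(\sqrt n+1)\sum_{\text{active}}e(Q),
$$
and so
$$
\sum_{\text{active}}e(Q)\ge\frac{\Lambda}{4\sqrt n}\,e(P).
$$
Call a child \emph{light} if $d(Q)/d(P)\le M^{-1}e(Q)/e(P)$. Apply Lemma \ref{sparse}, with $g=e$, in each of the cubes $Q_0$. If $M$ is large in terms of $\eps$, the cubes $Q^*$ of the light children are dominated by a family of total Euclidean size at most $\eps e(P)$. Then \eqref{packing} gives
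$$
\sum_{\text{light}}e(Q)\le C_T\Lambda\eps\,e(P)\le\frac{\Lambda}{8\sqrt n}\,e(P)
$$
for a suitable $\eps$. The essential point is that $\eps$, and hence $M\ge1$, does not depend on $\Lambda$. We may therefore choose $\Lambda=16\sqrt n\,M$. Summing over the active children that are not light, we find
$$
\sum_{\text{active}}d(Q)\ge\frac{\Lambda}{8\sqrt n\,M}\,d(P)=2d(P).
$$
An active child is either a member of $\mathcal P$ or a step counted in $N(\gamma)$, and it has only one parent. Summation over $\mathcal P$ gives
$$
2\sum_{\mathcal P}d(P)\le\sum_{\mathcal P}d(P)+N(\gamma),
$$
so $\sum_{\mathcal P}d(P)\le N(\gamma)$. Every forward step is a child of the root or of a member of $\mathcal P$. Thus \eqref{upper} proves \eqref{turning}.

\medskip
\noindent{\bf Step 3 - cutting off loops}. By \eqref{qs}, we can fix $T\ge1$ such that any chain $\sigma$ with ends $p,q$ satisfies
$$
e(\sigma)>T|p-q|\quad\Longrightarrow\quad d(p,q)\le\tfrac13c_0\,d(\sigma).
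$$
We argue by induction on the number of steps of the closed chain $\gamma$. Choose a subchain $\sigma$ with $e(\sigma)>T|p-q|$ and with the fewest steps. The whole chain qualifies, and $\sigma$ has at least two steps.

Close $\sigma$ by a step from $q$ to $p$, if $q\ne p$. Then \eqref{return} gives $N(\sigma)+d(p,q)\ge c_0d(\sigma)$, whence
$$
N(\sigma)\ge\tfrac23c_0\,d(\sigma)\ge2d(p,q).
$$
Step 2 applies to $\sigma$ with its last step removed. Therefore
$$
F(\sigma)\le K_T\big(N(\sigma)+d(\sigma)\big)+d(\sigma)\le K_1N(\sigma).
$$
Replace $\sigma$ by a single step from $p$ to $q$, or delete it if $p=q$. The new closed chain $\gamma'$ has fewer steps, and $N(\gamma')\le N(\gamma)-\frac12N(\sigma)$. By induction,
$$
F(\gamma)\le F(\sigma)+F(\gamma')\le K_1N(\sigma)+K\big(N(\gamma)-\tfrac12N(\sigma)\big).
$$
This is at most $KN(\gamma)$ for $K=\max\{1,2K_1\}$.
\end{proof}

\section{\large Proof of main results}\label{s4}

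\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps=\|u\|_\Gamma\le\eps_n$. If $\eps=0$, then $u$ is constant and $\phi(t,x)=e^{tu}x$ works. So assume $\eps>0$.

\medskip
\noindent{\bf Step 1 - a discrete flow}. Truncate and mollify $u$ to obtain bounded continuous functions $u_j\to u$ in $L^1_\loc$. By Lemma \ref{basic}, $\|u_j\|_\Gamma\le C\eps$. Choose reciprocals of integers $\theta_j\to0$ with
$$
\theta_j\|u_j\|_\infty\le1,\qquad\theta_j\|u_j\|_\infty^2\le\eps .
$$
Fix $j$ and write $\theta=\theta_j$. We construct Lipschitz maps $f_k:\R^n\to\R^n$ for $0\le k\le1/\theta$, starting from the identity $f_0$. Put $M_k=e^{-k\theta u_j}Df_k$.

Suppose that $|M_k-I|\le1/2$ a.e. Proposition \ref{circ}, applied to each component of $f_k$ with $t=k\theta$, gives a Lipschitz map $v_k$ with $v_k(0)=0$ and
$$
|Dv_k-u_jDf_k|\le C\eps\,e^{k\theta u_j}.
$$
Set $f_{k+1}=f_k+\theta v_k$. Then
$$
M_{k+1}-M_k=\big(e^{-\theta u_j}(1+\theta u_j)-1\big)M_k+\theta e^{-(k+1)\theta u_j}\big(Dv_k-u_jDf_k\big).
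$$
Since $|e^{-s}(1+s)-1|\le s^2$ for $|s|\le1$, we get
\begin{equation}\label{incr}
\|M_{k+1}-M_k\|_\infty\le C_2\eps\theta .
\end{equation}
If $C_2\eps_n\le1/2$, the construction continues up to $k=1/\theta$.

Integrate $Df_k=e^{k\theta u_j}M_k$ along segments and use \eqref{jn1}. This gives, with dimensional constants,
\begin{equation}\label{two}
|f_k(x)-f_k(y)|\approx\int_{[x,y]}e^{k\theta u_j}\,ds\approx|x-y|\exp\big(k\theta\,(u_j)_{B(x,|x-y|)}\big).
\end{equation}

\medskip
\noindent{\bf Step 2 - passage to the limit}. For $t\in[0,1]$, let $f_{j,t}$ and $M_{j,t}$ be the objects above with $k=\lfloor t/\theta_j\rfloor$. By \eqref{incr} and a diagonal argument, along a subsequence $M_{j,t}\to M_t$ weak-$*$ in $L^\infty$ for every $t$, and
$$
M_0=I,\qquad\|M_t-M_s\|_\infty\le C_2\eps|t-s| .
$$
For small $\eps_n$, the John--Nirenberg inequality bounds $e^{|u_j|}$ in $L^{8n}_\loc$. Hence $e^{t_ju_j}\to e^{tu}$ in $L^{4n}_\loc$ whenever $t_j\to t$ in $[0,1]$. Since $f_{j,t}(0)=0$, the maps $f_{j,t}$ converge weakly in $W^{1,2n}_\loc$, and locally uniformly, to a map $\phi(t,\cdot)$ with
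$$
D\phi(t,\cdot)=e^{tu}M_t .
$$
This proves \eqref{flow}. Passing to the limit in \eqref{two}, we obtain
$$
|\phi(t,x)-\phi(t,y)|\approx|x-y|\exp\big(t\,u_{B(x,|x-y|)}\big).
$$
Also $|u_{B(x,r)}-u_{B(x,r')}|\le C\eps(1+|\log(r/r')|)$. So $\phi(t,\cdot)$ is a quasisymmetric embedding of $\R^n$ into itself. It is therefore onto and quasiconformal.

\medskip
\noindent{\bf Step 3 - the vector field}. Both $t\mapsto M_t$ and $t\mapsto e^{tu}$ are Lipschitz with values in $L^{4n}_\loc$. So $t\mapsto\phi(t,\cdot)$ is Lipschitz with values in $W^{1,2n}_\loc$. By reflexivity it is differentiable for a.e.\ $t$, and
$$
D\partial_t\phi=e^{tu}\big(uM_t+\partial_tM_t\big),\qquad|\partial_tM_t|\le C_2\eps .
$$
Define $b(t,\cdot)=\partial_t\phi(t,\cdot)\circ\phi(t,\cdot)^{-1}$. By the Sobolev embedding, the flow equation holds for every $x$. Composition with a quasiconformal map preserves $W^{1,n}_\loc$ and obeys the chain rule, so
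$$
Db(t,\phi(t,x))=u(x)I+(\partial_tM_t)(x)\,M_t(x)^{-1}\quad\text{a.e.}
$$
The scalar term does not contribute to $S_Ab$. Hence $\|S_Ab\|_\infty\le C\eps$.

\medskip
\noindent{\bf Step 4 - the equivalences}. Assume (a). By Lemma \ref{basic}, $\|\eta(u)\|_\Gamma\le\eps_n$ for all $\tau$-Lipschitz $\eta$ once $\tau$ is small, so the first part gives (b). Next, (b) implies (c), because quasiconformal Jacobians are quantitatively strong $A_\infty$.

Assume (c). Replacing $u$ by $\tau u$, we may take $\tau=1$. By Lemma \ref{lower}, $\|\,|u-\lambda|\,\|_{\BMO}\le C$ for all $\lambda$. Letting $\lambda\to-\infty$ gives $\|u\|_{\BMO}\le C$. The same lemma shows that for almost every regular $\gamma$, simultaneously for all rational $\lambda$,
$$
\int_\gamma e^{-|u-\lambda|}\,ds\ge c\,\ell(\gamma)\exp\big(-|u-\lambda|_{B_\gamma}\big).
$$
Choose $\lambda$ within distance $1$ of $u_{B_\gamma}$. The right side is then at least $c\,\ell(\gamma)$, while the integrand is at most $1$. So there are $M$ and $\kappa>0$, depending only on $n$ and $A$, such that
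\begin{equation}\label{portion}
|u-u_{B_\gamma}|\le M\quad\text{on a proportion $\kappa$ of almost every regular $\gamma$}.
\end{equation}
For almost every regular $\gamma$, this holds on all of its countably many dyadic subcurves $\gamma|_I$. Apply Lemma \ref{JS} to $u\circ\gamma$, with $a_I$ the mean of $u$ over $B_{\gamma|_I}$. The differences $|a_I-a_{I'}|$ are controlled by $\|u\|_{\BMO}$. We conclude that $\|u\|_\Gamma\le C(n,A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(i) Write $w=e^{nu}$. Since $w\in RH_\infty\cap A_\infty$, we have $u\le u_B+C$ at every Lebesgue point of $u$ in any open ball $B$. By Fubini's theorem, $u\le u_{B_\gamma}+C$ a.e.\ on almost every regular $\gamma$. Together with Lemma \ref{lower}, this gives \eqref{portion}. As above, $u\in\BMO_\Gamma$, and Theorem \ref{main} applies to $tu$ for small $|t|$.

(ii) Let $\alpha>0$ and $w=\dist(\cdot,E)^\alpha$. Porosity gives
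$$
\delta_w(x,y)\approx|x-y|\big(|x-y|+\dist(x,E)\big)^{\alpha/n}.
$$
Suppose that $w$ is strong $A_\infty$ and that $[x,y]$ lies within $|x-y|/k$ of $E$. Then \eqref{strong}, with $k$ equal steps, gives $1\le Ck^{-\alpha/n}$. So $k$ is bounded, and $E$ is porous on lines.

Conversely, let $E$ be porous on lines with constant $\kappa$. We claim that, for some $\kappa'>0$, every regular $\gamma$ has a point at distance at least $\kappa'\ell(\gamma)$ from $E$. Otherwise, after rescaling and translating, there are regular curves $\gamma_j$ of length $1$ starting at $0$ that lie within $1/j$ of sets $E_j$, each porous on lines with constant $\kappa$. A subsequence converges uniformly to a nonconstant Lipschitz curve. Near a point where that curve has a nonzero derivative, some short segment $S$ lies within $\kappa\ell(S)/2$ of it. For large $j$ this contradicts the porosity of $E_j$.

Put $u=\log\dist(\cdot,E)$ and $a(x,r)=\log(\dist(x,E)+r)$. By the claim, $|u-a(\gamma(0),\ell(\gamma))|\le M$ on a fixed proportion of every regular $\gamma$. Lemma \ref{JS} then bounds the mean of $|u-a(\gamma(0),\ell(\gamma))|$ over $\gamma$ by a constant. Averaging over segments, as in Lemma \ref{basic}, shows that $u\in L^1_\loc$ and $|u_{B(x,r)}-a(x,r)|\le C$. Hence $u\in\BMO_\Gamma$, and Theorem \ref{main} applies to its small multiples.
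\end{proof}

\begin{proof}[Proof of Theorem \ref{param}]
A bi-Lipschitz homeomorphism is strongly quasisymmetric. Conversely, let $h$ be strongly quasisymmetric, and use the notation of Section \ref{s3}. For each $i$ and $x\ne y$, put
$$
c_i(x,y)=\begin{cases}-d(x,y)&\text{if }y_i-x_i=\max_k|y_k-x_k|,\\ Kd(x,y)&\text{otherwise.}\end{cases}
$$
By Proposition \ref{cone} and Lemma \ref{pot}, there is a function $v_i$ with $v_i(y)-v_i(x)\le c_i(x,y)$. It is $K$-Lipschitz for $d$. It also satisfies $|v_i(x)-v_i(y)|\ge d(x,y)$ whenever $|x_i-y_i|=\max_k|x_k-y_k|$. Every pair $x,y$ has such an index $i$. So $f=(v_1,\dots,v_n)$ satisfies
$$
d(x,y)\le|f(x)-f(y)|\le\sqrt n\,K\,d(x,y).
$$
In particular $f$ is a quasisymmetric embedding of $\R^n$ into itself, and hence it is onto. Thus $f\circ h^{-1}:X\to\R^n$ is a bi-Lipschitz homeomorphism.

For a strong $A_\infty$ weight, the identity from $\R^n$ to $(\R^n,d_w)$ is quasisymmetric. So the quasisymmetric parametrizations of $(\R^n,d_w)$ are exactly the quasiconformal self-maps of $\R^n$. This gives the statement about weights.
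\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix $\eps>0$ and a ball $B$, and normalize $e(B)=d(B)=1$. Let $s<1$ exceed both Assouad dimensions. For small $\lambda$, let $U$ be the set of points of $B$ within Euclidean distance $\lambda$ of $E$. By \eqref{qs} and the dimension hypothesis,
$$
\mathcal H^1_\infty(U)\le C\lambda^{1-s},\qquad\mathcal H^1_\infty(hU)\le C\omega(C\lambda)^{1-s}.
$$
Fix $\lambda$ so that both numbers are at most $\eps/2$.

Let $A\subset B\setminus U$ be nonempty and pick $x\in A$. Then $e(A)\approx d(A)$, with constants depending on $\lambda$. If $e(A)\ge\lambda/4$, this follows from quasisymmetry. Otherwise $A\subset B(x,\lambda/2)$, and on that ball $h$ is bi-Lipschitz with a scale factor comparable to $1$.

Thus the two contents are comparable on subsets of $B\setminus U$, and both are small on $U$. This verifies \eqref{sqs}, and Theorem \ref{param} applies.
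\end{proof}

\end{document}
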